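\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\acts}{\curvearrowright}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}

\title{Unique Cartan subalgebras and C*-superrigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46L05; Secondary 37B05, 37A20}

\begin{document}

\begin{abstract}
We prove that the reduced crossed product of a free minimal action of any countable group on an extremally disconnected compact space has a unique Cartan subalgebra up to unitary conjugacy. This covers Furstenberg boundaries of C*-simple groups and all simple quotients of uniform Roe algebras of groups. As a consequence, the C*-algebra alone determines the action up to continuous orbit equivalence, among all topological dynamical systems. For totally minimal homeomorphisms it determines the action up to conjugacy, which is a C*-algebraic counterpart of W*-superrigidity. It also follows that a finitely generated group is determined up to bi-Lipschitz equivalence by any one simple quotient of its uniform Roe algebra. Our algebras are non-separable, and necessarily so: the uniqueness theorem fails for every free minimal action on an infinite compact metrizable space.
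\end{abstract}

\maketitle
\setlength{\parindent}{0cm}\setlength{\parskip}{0.3cm}

\section{Introduction}

A group action on a space produces an operator algebra, the crossed product, which contains the algebra of functions on the space. For free actions this subalgebra is a Cartan subalgebra, and the inclusion records the orbit structure completely. In ergodic theory this goes back to Singer and Feldman--Moore. The topological version is due to Li \cite[Theorem~1.2]{Li}: topologically free systems are continuously orbit equivalent precisely when some isomorphism of their reduced crossed products matches up the algebras of functions.

Here $G\acts X$ and $H\acts Y$ are \emph{continuously orbit equivalent} if there are a homeomorphism $\varphi:X\to Y$ and continuous maps $a:G\times X\to H$, $b:H\times Y\to G$ with
\[
\varphi(g.x)=a(g,x).\varphi(x),\qquad \varphi^{-1}(h.y)=b(h,y).\varphi^{-1}(y).
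\]
They are \emph{conjugate} if $a$ can be taken to be a group isomorphism, independent of $x$.

These results take the subalgebra as given. The harder question is the following:
\begin{quote}
Can the crossed product determine the dynamical system when no subalgebra is specified?
\end{quote}
For von Neumann algebras the answer is yes, because Cartan subalgebras can be unique. The first examples are due to Ozawa and Popa \cite{OP}, and a definitive result is:

\begin{theorem}[\cite{PV14}]
For every free ergodic probability measure preserving action $\mathbb F_n\acts X$ with $n\geq2$, all Cartan subalgebras of $L^\infty(X)\rtimes\mathbb F_n$ are unitarily conjugate.
\end{theorem}

Uniqueness theorems of this kind combine with orbit equivalence rigidity to give W*-superrigid actions, which the crossed product determines up to conjugacy \cite{PV10,Io}.

In topological dynamics, the second half of this scheme is available \cite{BT,Li,CJ,Ji}, but the first half has been missing. For simple C*-algebras the known results point the other way. The crossed product of a Cantor minimal system only remembers the strong orbit equivalence class \cite{GPS}, and Li and Renault \cite{LR}, who began the systematic study of the uniqueness problem, found infinitely many Cartan subalgebras in large classes of classifiable algebras. The known uniqueness theorems concern type I algebras \cite{LR,BR} and uniform Roe algebras \cite{WW,Vig}. In the latter case they apply only to Cartan subalgebras which are co-separable and isomorphic to $\ell^\infty$, and other Cartan subalgebras can exist \cite{WW}.

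We prove a uniqueness theorem for simple crossed products which holds for all groups and for all Cartan subalgebras. A compact Hausdorff space is \emph{Stonean} if it is extremally disconnected, i.e., closures of open sets are open. By a \emph{Stonean system} we mean a free minimal action of a countably infinite group on a Stonean space. Furstenberg boundaries of C*-simple groups and universal minimal flows are examples. Moreover, every topologically free minimal system on a compact space has a canonical Stonean extension, its Gleason cover.

\begin{theorem}\label{main1}
Let $G\acts X$ be a Stonean system. For every Cartan subalgebra $B$ of $C(X)\rtimes_rG$ there is a unitary $U\in C(X)\rtimes_rG$ with $B=UC(X)U^*$.
\end{theorem}

To the best of our knowledge, no unital simple infinite-dimensional C*-algebra was previously known to have a unique Cartan subalgebra, even up to automorphisms. Our examples are non-separable. This cannot be avoided: Proposition~\ref{metrizable} shows that the conclusion of Theorem~\ref{main1} fails for every metrizable system.

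Theorem~\ref{main1} allows us to remove the subalgebra from Li's theorem. Even topological freeness of the second system becomes automatic.

\begin{theorem}\label{main2}
Let $G\acts X$ be a Stonean system, and let $H\acts Y$ be any action of a countable group on a locally compact Hausdorff space. Then $C(X)\rtimes_rG\cong C_0(Y)\rtimes_rH$ if and only if $H\acts Y$ is free and continuously orbit equivalent to $G\acts X$.
\end{theorem}

This leads to actions which are C*-superrigid in the strongest sense.

\begin{theorem}\label{main3}
Let $T$ be a homeomorphism of an infinite Stonean space $X$ all of whose non-zero powers are minimal, for instance the Gleason cover of an irrational rotation. Let $H\acts Y$ be any action of a countable group on a locally compact Hausdorff space. If $C_0(Y)\rtimes_rH\cong C(X)\rtimes_T\Z$, then $H\acts Y$ is conjugate to $\Z\acts X$.
\end{theorem}

There is also an application to geometric group theory. The uniform Roe algebra $C^*_u(G)=\ell^\infty(G)\rtimes_rG$ determines $G$ up to coarse equivalence \cite{BBFKVW}, and even up to bijective coarse equivalence \cite{Vig}. It turns out that a single simple quotient suffices.

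\begin{corollary}\label{roe}
Let $G$ and $H$ be countably infinite groups. Every simple quotient of $C^*_u(G)$ has a unique Cartan subalgebra up to unitary conjugacy. Moreover, $C^*_u(G)$ and $C^*_u(H)$ have a simple quotient in common if and only if there is a bijective coarse equivalence $G\to H$. For finitely generated groups, this means that they are bi-Lipschitz equivalent.
\end{corollary}

The proof of Theorem~\ref{main1} has three ingredients.

The first is uniform approximation. Every projection in $C(X)$ is close to a finite sum of normalisers of $B$. We show that, in a suitable sense, the number of summands does not depend on the projection, and deduce that the states attached to the characters of $B$ have large atoms on $X$. Both steps are modelled on the rigidity theory of Roe algebras, the first on \cite{SW,BF} and the second on the key estimate of \cite{BBFKVW}. Those arguments use minimal projections and treat two copies of $\ell^\infty$ symmetrically. Our algebras have no minimal projections, and nothing is assumed about $B$.

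The second ingredient turns these atoms into a conjugacy of corners.

\begin{theorem}\label{local}
Let $G\acts X$ be a Stonean system and $B$ a Cartan subalgebra of $C(X)\rtimes_rG$. Then the spectrum of $B$ is Stonean, and there is a non-zero partial isometry $v\in C(X)\rtimes_rG$ with $v^*v\in C(X)$, $vv^*\in B$ and $vC(X)v^*=vv^*B$.
\end{theorem}

We obtain $v$ by averaging, as in Popa's intertwining technique \cite{Po}. The point is that the averages converge in norm. For Roe algebras, a related approximation of implementing unitaries appears in \cite{MV}.

The third ingredient lets us pass from corners to the whole algebra. Clopen sets $P,Q\subseteq X$ are \emph{equidecomposable} if there is a finite clopen partition $P=\bigsqcup_gP_g$, indexed by group elements, with $Q=\bigsqcup_gg.P_g$.

\begin{theorem}\label{equi}
Let $G\acts X$ be a Stonean system. If $1_P$ and $1_Q$ are Murray--von Neumann equivalent in $C(X)\rtimes_rG$, then $P$ and $Q$ are equidecomposable.
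\end{theorem}

As in \cite{MU}, we build a matching step by step along a dense sequence. The condition which we preserve is invertibility of an operator, in place of Hall's condition.

Preliminaries are collected in \S~\ref{sec-pre}, and \S~\ref{sec-ex} contains examples and the metrizable counterexamples. Uniform approximation is the subject of \S~\ref{sec-unif}. Theorems~\ref{local} and~\ref{equi} are proved in \S~\ref{sec-local} and \S~\ref{sec-equi}, and the main results are deduced in \S~\ref{sec-concl}.

\section{Stonean spaces, crossed products and Cartan pairs}\label{sec-pre}

Groups are countable and discrete. Spaces are Hausdorff, but need not be metrizable. For clopen sets $P,Q,R$ we write $p,q,r$ for the corresponding projections, and we identify clopen partitions with finite families of projections.

In a Stonean space, disjoint open sets have disjoint closures. We say that a totally disconnected compact space has the \emph{separation property} if, whenever $U_1,V_1,U_2,V_2,\dots$ are pairwise disjoint clopen sets, some clopen set contains all $U_n$ and misses all $V_n$. The next two lemmas are classical.

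\begin{lemma}\label{sep}
\textup{(a)} Closed subspaces of Stonean spaces have the separation property.

\textup{(b)} A space with the separation property in which every disjoint family of non-empty clopen sets is countable is Stonean.
\end{lemma}

\begin{proof}
(a) Lift $U_1,V_1,U_2,\dots$ to clopen subsets of the Stonean space, and remove from each lift the preceding ones. The closure of the union of the lifts of the $U_n$ is clopen and misses the lifts of the $V_n$.

(b) Given an open set $U$, choose maximal disjoint families of non-empty clopen sets inside $U$ and inside the complement of $\overline U$. A clopen set containing the first family and missing the second equals $\overline U$.
\end{proof}

\begin{lemma}[Frol\'{\i}k]\label{frolik}
A homeomorphism $\phi:U\to V$ between clopen subsets of a Stonean space has an open fixed point set.
\end{lemma}

\begin{proof}
Let $W\subseteq U$ be maximal among open sets with $W\cap\phi(W)=\emptyset$. Its closure has the same property, so $W$ is clopen. The clopen set $W'=W\cup\phi(W)\cup\phi^{-1}(W\cap V)$ contains no fixed point. If a point of $U\setminus W'$ were not fixed, we could add a neighbourhood of it to $W$. So the fixed point set is $U\setminus W'$.
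\end{proof}

In particular, topologically free actions on Stonean spaces are free.

We write $u_g$ for the canonical unitaries of $C(X)\rtimes_rG$, and $E$ for the faithful conditional expectation onto $C(X)$. For a finite set $F\subseteq G$, call a clopen set $P$ \emph{$F$-small} if $g.P\cap P=\emptyset$ for all $g\in F\setminus\{e\}$. If the action is free and $X$ is totally disconnected, then $X$ has a partition into $F$-small sets.

\begin{lemma}\label{cp}
Let $G$ act freely on a totally disconnected compact space $X$.

\textup{(a)} For $a\in C(X)\rtimes_rG$ and $x\in X$, we have $\|pap-E(a)(x)p\|\to0$ as the clopen neighbourhood $P$ of $x$ shrinks.

\textup{(b)} The simple quotients of $C(X)\rtimes_rG$ are the algebras $C(M)\rtimes_rG$, where $M\subseteq X$ is a minimal closed invariant set.
\end{lemma}

\begin{proof}
If $a=\sum_{g\in F}f_gu_g$ and $P$ is $F$-small, then $pap=E(a)p$. By density we obtain (a), and also $\sum_{p\in\cP}pap\to E(a)$ along the net of clopen partitions $\cP$. Hence $E(I)\subseteq I$ for every closed ideal $I$.

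If $I$ is proper, then all functions in $I\cap C(X)$ vanish on some minimal set $M$. For $a\in I$, the function $E(a^*a)$ vanishes on $M$, so $a$ maps to $0$ in $C(M)\rtimes_rG$. Applied to $X=M$, this shows that $C(M)\rtimes_rG$ is simple, and (b) follows.
\end{proof}

Let $D$ be a maximal abelian subalgebra of a unital C*-algebra $A$. An element $n\in A$ is a \emph{normaliser} if $nDn^*\cup n^*Dn\subseteq D$. We call $D$ a \emph{Cartan subalgebra} if the normalisers span a dense subspace and there is a faithful conditional expectation $E_D:A\to D$. A normaliser $n$ induces a homeomorphism from $\{n^*n>0\}$ onto $\{nn^*>0\}$ in the spectrum of $D$. We need the reconstruction theorem of Kumjian and Renault without separability assumptions.

\begin{theorem}[\cite{Ren,Raad}]\label{KR}
Let $D\subseteq A$ be a Cartan subalgebra with spectrum $\Omega$. There is a twist $\Sigma$ over an effective locally compact Hausdorff \'etale groupoid $\cG$ with unit space $\Omega$ such that $(A,D)\cong(C^*_r(\cG,\Sigma),C(\Omega))$, and $E_D$ is restriction to $\Omega$. Conversely, every such twist yields a Cartan pair, and the pair determines $\cG$.
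\end{theorem}

With this theorem in place of \cite{Ren}, the proof of \cite[Theorem~1.2]{Li} applies without second countability.

For $\omega\in\Omega$, the regular representation $\pi_\omega$ of $A$ acts on a Hilbert space with an orthonormal basis $(\delta_\gamma)$ indexed by the arrows with source $\omega$. If $\gamma$ has range $\omega'$, then
\begin{equation}\label{reg}
\pi_\omega(f)\delta_\gamma=f(\omega')\delta_\gamma\quad(f\in D),\qquad
\langle\pi_\omega(a)\delta_\gamma,\delta_\gamma\rangle=E_D(a)(\omega')\quad(a\in A).
\end{equation}
Sections supported in a bisection span a dense subspace of $A$. Each of them acts, in every $\pi_\omega$, by a matrix with at most one non-zero entry per column.

\begin{lemma}\label{simple}
In Theorem~\ref{KR}, assume that $A$ is simple and infinite-dimensional.

\textup{(a)} If $U\subseteq\Omega$ is open and non-empty, then every point of $\Omega$ has an open neighbourhood homeomorphic to an open subset of $U$. Moreover, $\Omega$ has no isolated points.

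\textup{(b)} If $\Omega$ is totally disconnected and $r\in D$ is a non-zero projection, then there are partial isometries $w_1,\dots,w_k$ normalising $D$ with $\sum_iw_iw_i^*=1$ and $w_i^*w_i\leq r$.

\textup{(c)} If $\Omega$ is Stonean, then $\cG$ is principal.
\end{lemma}

\begin{proof}
Let $0\neq f\in D$ be positive and supported in $U$, and let $\omega\in\Omega$. By simplicity, the elements $nfa$, with $n$ a normaliser and $a\in A$, span a dense subspace. So the state $a\mapsto E_D(a)(\omega)$ is non-zero on one of them. By the Cauchy--Schwarz inequality, $h=nf^2n^*\in D$ satisfies $h(\omega)>0$. The normaliser $nf$ induces a homeomorphism from an open subset of $U$ onto $\{h>0\}$. In particular, an isolated point would force $\Omega$ to be finite. Then $\cG$, being effective, would be finite, and $A$ would be finite-dimensional. This proves (a).

For (b), take $f=r$ and a clopen neighbourhood $Q\subseteq\{h>0\}$ of $\omega$. Then $w=h^{-1/2}qnr$ is a normaliser with $ww^*=q$ and $w^*w\leq r$. Cover $\Omega$ by finitely many such sets $Q$ and make them disjoint.

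For (c), place an isotropy arrow in a compact open bisection. By Lemma~\ref{frolik}, the arrow lies in the interior of the isotropy. So it is a unit.
\end{proof}

\section{Uniqueness of Cartan subalgebras: Examples and counterexamples}\label{sec-ex}

\begin{example}
The Gleason cover $\tilde Z$ of a compact space $Z$ is the Stone space of its regular open sets \cite{Gl}. It is Stonean, and $C(\tilde Z)$ is the algebra of bounded Borel functions on $Z$ modulo meagre sets. Every action on $Z$ lifts to $\tilde Z$. No proper closed subset of $\tilde Z$ maps onto $Z$, so minimality and topological freeness lift as well. By Lemma~\ref{frolik}, the Gleason cover of a topologically free minimal action of an infinite group is a Stonean system. If all non-zero powers of a homeomorphism of $Z$ are minimal, the same holds for its lift.
\end{example}

\begin{example}
The Furstenberg boundary $\partial_FG$ is minimal and Stonean, and it is free exactly when $G$ is C*-simple \cite{KK,BKKO}. If $G$ is also exact, then $C(\partial_FG)\rtimes_rG$ is nuclear \cite{KK}. So Theorem~\ref{main1} applies to the simple nuclear algebra $C(\partial_F\mathbb F_2)\rtimes_r\mathbb F_2$.
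\end{example}

\begin{example}\label{minsets}
Let an infinite group $G$ act freely on a Stonean space, and let $M$ be a minimal closed invariant subset. As $M$ has a countable dense subset, it is Stonean by Lemma~\ref{sep}. So $G\acts M$ is a Stonean system. This applies to the action on $\beta G$, which is free by Lemma~\ref{frolik}. In that case $M$ is the universal minimal flow of $G$.
\end{example}

The homogeneity theorem of Kishimoto, Ozawa and Sakai \cite{KOS} says that the automorphisms of a separable simple C*-algebra act transitively on its pure states. It quickly rules out metrizable examples.

\begin{proposition}\label{metrizable}
Let $G\acts X$ be a free minimal action on an infinite compact metrizable space. Then $A=C(X)\rtimes_rG$ has a Cartan subalgebra which is not unitarily conjugate to $C(X)$.
\end{proposition}

\begin{proof}
The algebra $A$ is simple. Fix $x\in X$, and let $\omega_x(a)=E(a)(x)$ be the pure state given by $\delta_x\in\ell^2(G.x)$.

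The states whose restriction to $C(X)$ is a non-atomic measure form a convex $G_\delta$ set. We claim that it is dense. It suffices to approximate the state given by a finitely supported unit vector $\sum_gc_g\delta_{g.x}$. To do so, average the states given by $\sum_gc_g\delta_{g.z}$ over $z$, using a non-atomic probability measure concentrated near $x$.

The pure states also form a dense $G_\delta$ set \cite[11.2.4]{Dix}. So some pure state is non-atomic on $C(X)$, and by \cite{KOS} it equals $\omega_x\circ\gamma$ for an automorphism $\gamma$. Then $\omega_x$ is non-atomic on the Cartan subalgebra $\gamma(C(X))$. But $\omega_x$ is atomic on every unitary conjugate of $C(X)$, since $C(X)$ acts diagonally on $\ell^2(G.x)$.
\end{proof}

\section{Uniform approximation via a gliding hump}\label{sec-unif}

\begin{definition}
Let $\pi$ be a unital representation of a C*-algebra $A$. A \emph{filtration} for $\pi$ is an increasing sequence $(\cS_N)$ of sets of bounded operators with the following properties:
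\begin{itemize}
\item each $\cS_N$ is closed in the weak operator topology and under scalar multiples;
\item for every $N$ there is $L$ with $\cS_N+\cS_N\subseteq\cS_L$ and $\cS_N\cS_N\subseteq\cS_L$;
\item for every $a\in A$, the norm distance $d_N(a)$ from $\pi(a)$ to $\cS_N$ tends to $0$.
\end{itemize}
\end{definition}

The set of operators at distance at most $\eps$ from $\cS_N$ is the sum of $\cS_N$ and the ball of radius $\eps$. That ball is weakly compact, so this set is weakly closed.

We use two filtrations. First, call a representation on $\ell^2(I)$ \emph{sparse} if the sets of operators with at most $N$ non-zero entries per column form a filtration. The representation $\bigoplus_\omega\pi_\omega$ attached to any Cartan subalgebra is sparse.

Secondly, let $G\acts X$ be free, and let $F_N$ be an increasing sequence of finite sets exhausting $G$. The crossed product acts faithfully on $\ell^2(X)$. The operators which map each $\delta_x$ into $\ell^2(F_N.x)$ form the \emph{propagation filtration}.

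\begin{proposition}\label{uniform}
Let $A$ be unital, simple and infinite-dimensional, and let $D$ be a Cartan subalgebra with Stonean spectrum. For every filtration for a representation $\pi$ of $A$,
\[
\sup\{d_N(c):c\in D\text{ a projection}\}\longrightarrow0\qquad(N\to\infty).
\]
\end{proposition}

\begin{proof}
All projections in this proof lie in $D$. Call $r$ \emph{$\eps$-tame} if there is $N$ with $d_N(c)\leq\eps$ for all projections $c\leq r$. Fix $\eps>0$.

\emph{Step 1: Some non-zero projection is $2\eps$-tame.} Assume not. Starting from $r_0=1$ and $a_0=0$, we construct non-zero projections $r_n\leq r_{n-1}$ and projections $a_n$ such that $a_n-a_{n-1}$ is a projection below $r_{n-1}-r_n$, and
\begin{equation}\label{hump}
d_n(a_n+c')>\eps\quad\text{for all projections }c'\leq r_n.
\end{equation}
There is a projection $c\leq r_{n-1}$ with $d_n(a_{n-1}+c)>\eps$. Otherwise, writing $c=(a_{n-1}+c)-a_{n-1}$ would show that $r_{n-1}$ is $2\eps$-tame.

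Having distance more than $\eps$ from $\cS_n$ is a weakly open condition. So there are vectors $\xi_1,\dots,\xi_l$ and $\eta>0$ such that $d_n(a)>\eps$ whenever $\|\pi(a-a_{n-1}-c)\xi_j\|<\eta$ for all $j$. By Lemma~\ref{simple}(a), $r_{n-1}$ dominates arbitrarily many orthogonal non-zero projections. Hence there is $0\neq r_n\leq r_{n-1}$ with $\|\pi(r_n)\xi_j\|<\eta$ for all $j$. Put $a_n=a_{n-1}+c(1-r_n)$. For $c'\leq r_n$, the difference $(a_n+c')-(a_{n-1}+c)=c'-cr_n$ is a contraction in $r_nD$. This gives \eqref{hump}.

By the separation property, there is a projection $a$ with $a(r_{n-1}-r_n)=a_n-a_{n-1}$ for all $n$. Then $a=a_n+ar_n$, so $d_n(a)>\eps$ for all $n$. This is impossible.

\emph{Step 2: The unit is $4\eps$-tame.} Let $r\neq0$ be $2\eps$-tame, with constant $N$, and choose $w_1,\dots,w_k$ as in Lemma~\ref{simple}(b). Any projection $c$ can be written as $c=\sum_iw_ic_iw_i^*$, where $c_i=w_i^*cw_i\leq r$. Choose $s_i\in\cS_N$ with $\|\pi(c_i)-s_i\|\leq2\eps$. Since the $w_i$ have orthogonal ranges,
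\[
\Big\|\pi(c)-\sum_i\pi(w_i)s_i\pi(w_i^*)\Big\|\leq\max_i\|\pi(c_i)-s_i\|\leq2\eps.
\]
We have $\|s_i\|\leq1+2\eps$. So we may replace $\pi(w_i)$ and $\pi(w_i^*)$ by elements of some $\cS_M$, chosen independently of $c$, at a further cost of $2\eps$. The resulting sum lies in a set $\cS_L$ which does not depend on $c$.
\end{proof}

\begin{proposition}\label{atoms}
Let $G\acts X$ be a Stonean system, and let $\pi$ be a sparse representation of $C(X)\rtimes_rG$ on $\ell^2(I)$. There is $m>0$ such that, for every $i\in I$, the measure on $X$ given by $f\mapsto\langle\pi(f)\delta_i,\delta_i\rangle$ has an atom of mass at least $m$.
\end{proposition}

\begin{proof}
We suppress $\pi$. By Proposition~\ref{uniform}, there is $N$ with $d_N(c)\leq1/4$ for all projections $c\in C(X)$. Let $p_1,\dots,p_k$ be a clopen partition of $X$, put $\eta=\max_j\|p_j\delta_i\|^2$, and let $u=\sum_j\pm p_j$ with independent uniform signs.

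The unit vector $u\delta_i$ lies within $1/2$ of a vector with at most $2N$ non-zero coordinates. These coordinates carry at least $3/4$ of its squared norm. By the Cauchy--Schwarz inequality,
\[
\sum_{l\in I}|\langle u\delta_i,\delta_l\rangle|^4\geq\frac9{32N}.
\]
On the other hand, put $\sigma_l^2=\sum_j|\langle p_j\delta_i,\delta_l\rangle|^2$. Then $\sum_l\sigma_l^2=1$ and $\sigma_l^2\leq\sum_j\|p_j\delta_i\|^2\|p_j\delta_l\|^2\leq\eta$. The fourth moment of a sum with random signs is at most three times the square of its second moment. So the left hand side above has expectation at most $3\sum_l\sigma_l^4\leq3\eta$.

Thus $\eta\geq m:=3/(32N)$ for every partition. If all atoms had mass less than $m$, compactness would provide a partition with $\eta<m$.
\end{proof}

\section{From uniform approximation to conjugacy of corners}\label{sec-local}

In this section, $G\acts X$ is a Stonean system, $A=C(X)\rtimes_rG$, and $B=C(Y)$ is an arbitrary Cartan subalgebra of $A$. For $y\in Y$ and $x\in X$, define probability measures $\mu_y$ on $X$ and $\nu_x$ on $Y$ by
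\[
\int f\,d\mu_y=E_B(f)(y)\quad(f\in C(X)),\qquad \int b\,d\nu_x=E(b)(x)\quad(b\in B).
\]

\subsection{The spectrum of $B$}

\begin{lemma}\label{compare}
We have $\mu_y(\{x\})\leq\nu_x(\{y\})$ for all $x\in X$ and $y\in Y$.
\end{lemma}

\begin{proof}
Let $b\in B$ satisfy $0\leq b\leq1$ and $b(y)=1$, and let $P$ be a clopen neighbourhood of $x$. By \eqref{reg},
\[
\mu_y(\{x\})\leq\|\pi_y(p)\delta_y\|^2=\|\pi_y(pb)\delta_y\|^2\leq\|pb^2p\|.
\]
By Lemma~\ref{cp}(a), the right hand side tends to $\int b^2\,d\nu_x$ as $P$ shrinks. Now take the infimum over $b$.
\end{proof}

\begin{proposition}\label{embed}
There are $m>0$, a non-empty clopen set $Q\subseteq Y$ and a continuous injection $\theta:Q\to X$ with $\mu_y(\{\theta(y)\})\geq m$ for all $y\in Q$.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{atoms} to $\bigoplus_y\pi_y$. By \eqref{reg}, we find that
\[
m:=\inf_{y\in Y}\max_{x\in X}\mu_y(\{x\})>0.
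\]
The function $(y,x)\mapsto\mu_y(\{x\})$ is upper semicontinuous, so $Z=\{(y,x):\mu_y(\{x\})\geq m\}$ is closed. It projects onto $Y$.

Choose $y_0$ such that all atoms of $\mu_{y_0}$ have mass less than $2m$, and then a clopen partition $P_1,\dots,P_k$ of $X$ with $\mu_{y_0}(P_j)<2m$. The inequalities $\mu_y(P_j)<2m$ hold for all $y$ in an open neighbourhood $U_0$ of $y_0$. The projections to $Y$ of the sets $Z\cap(Y\times P_j)$ form a finite closed cover. So one of them contains a non-empty open set $U_1\subseteq U_0$. For this $j$ and for $y\in U_1$, there is exactly one point $\theta(y)\in P_j$ with $(y,\theta(y))\in Z$. The map $\theta:U_1\to P_j$ has closed graph, so it is continuous.

By Lemma~\ref{compare}, $m':=\inf_{y\in U_1}\nu_{\theta(y)}(\{y\})$ is positive. Choose $y_1\in U_1$ with $\nu_{\theta(y_1)}(\{y_1\})<2m'$. Then choose $b\in B$, with $0\leq b\leq1$ and $b=1$ near $y_1$, such that $E(b)(\theta(y_1))<2m'$. On a compact neighbourhood $K\subseteq U_1$ of $y_1$ we have $b=1$ and $E(b)\circ\theta<2m'$. If distinct points $y,y'\in K$ had the same image $x$, then
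\[
2m'\leq\nu_x(\{y,y'\})\leq E(b)(x)<2m'.
\]
So $\theta$ embeds $K$ into $X$, and $K$ is totally disconnected. Let $Q$ be a non-empty clopen subset of $K$ contained in the interior of $K$.
\end{proof}

\begin{corollary}\label{stonean}
The space $Y$ is Stonean, and the groupoid of $(A,B)$ is principal.
\end{corollary}

\begin{proof}
By Lemma~\ref{simple}(a) with $U=Q$, the space $Y$ is totally disconnected. By Lemma~\ref{simple}(b), it is a finite disjoint union of clopen sets, each homeomorphic to a clopen subset of $Q$ and hence to a closed subspace of $X$. So $Y$ has the separation property. As $A$ acts faithfully on the separable space $\ell^2(G.x)$, every orthogonal family of non-zero projections in $B$ is countable. Now apply Lemma~\ref{sep}(b) and Lemma~\ref{simple}(c).
\end{proof}

\subsection{Construction of the intertwiner}

Thanks to Corollary~\ref{stonean}, we can now use Proposition~\ref{uniform} with the roles of $B$ and $C(X)$ reversed.

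\begin{proof}[Proof of Theorem~\ref{local}]
Take $m$, $Q$ and $\theta$ from Proposition~\ref{embed}. As $\theta$ is injective, $\alpha(f)=f\circ\theta$ defines a surjective $*$-homomorphism $\alpha:C(X)\to qB$. For a clopen partition $\cP$ of $X$, put
\[
T_\cP=\sum_{p\in\cP}\alpha(p)p\in qA.
\]
This is the average of $\alpha(u)u$ over all $u=\sum_{p\in\cP}\pm p$, so it is a contraction. We will show that the net $(T_\cP)$ converges in norm.

\emph{Step 1: A strong limit.} Let $\rho$ be one of the regular representations attached to $B$. It is faithful because $A$ is simple. Since the groupoid is principal, its basis $(\delta_y)$ is indexed by an orbit $O\subseteq Y$. For $x\in X$, let $e_x$ be the strong limit of $\rho(p)$ as $P$ shrinks to $x$. These projections are pairwise orthogonal, they satisfy $\rho(f)e_x=f(x)e_x$, and $\|e_x\delta_y\|^2=\mu_y(\{x\})$ by \eqref{reg}.

For $y\in O\cap Q$ we have $\rho(T_\cP^*)\delta_y=\rho(p)\delta_y$, where $P$ is the member of $\cP$ containing $\theta(y)$. For the other $y\in O$ we have $\rho(T_\cP^*)\delta_y=0$. Hence $\rho(T_\cP^*)$ converges strongly to the operator $S$ with
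\[
S\delta_y=e_{\theta(y)}\delta_y\quad(y\in O\cap Q),\qquad S\delta_y=0\quad(y\in O\setminus Q).
\]
The vectors $e_{\theta(y)}\delta_y$ are pairwise orthogonal, because $\theta$ is injective, and their squared norms are at least $m$. Therefore
\begin{equation}\label{S}
S^*S\geq m\rho(q),\qquad S\rho(\alpha(f))=\rho(f)S\quad(f\in C(X)).
\end{equation}

\emph{Step 2: An off-diagonal estimate.} Let $\eps>0$. Apply Proposition~\ref{uniform} to $D=B$ and the propagation filtration. We obtain a finite set $F\subseteq G$ such that $\|p_1cp_2\|\leq\eps$ for all projections $c\in B$ and all clopen sets $P_1,P_2\subseteq X$ with $P_1\cap F.P_2=\emptyset$.

Fix such sets $P_1,P_2$. For $u$ as above, $\alpha(u)$ is a difference of two projections in $B$, so $\|p_1u\alpha(u)p_2\|\leq2\eps$. Averaging gives $\|p_1T_\cP^*p_2\|\leq2\eps$ for every $\cP$, and hence $\|\rho(p_1)S\rho(p_2)\|\leq2\eps$. By \eqref{S},
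\begin{equation}\label{off}
\sqrt m\,\|\alpha(p_1)p_2\|\leq\|S\rho(\alpha(p_1)p_2)\|=\|\rho(p_1)S\rho(p_2)\|\leq2\eps.
\end{equation}
In particular, \eqref{off} holds for any two disjoint clopen subsets of an $F$-small set.

\emph{Step 3: Norm convergence.} Let $\cP$ consist of $F$-small sets, and let $\cP'$ refine $\cP$. Then $T_\cP-T_{\cP'}=\sum_{p\in\cP}\Delta_p$, where $\Delta_p$ is the sum of $\alpha(p')p''$ over all ordered pairs of distinct $p',p''\in\cP'$ below $p$. Since $\Delta_p\in\alpha(p)Ap$, we have
\[
\|T_\cP-T_{\cP'}\|=\max_{p\in\cP}\|\Delta_p\|.
\]
Let $r$ be the sum of a uniformly random subfamily of the members of $\cP'$ below $p$. The expectation of $\alpha(r)(p-r)$ is $\Delta_p/4$. So \eqref{off} yields $\|\Delta_p\|\leq8\eps/\sqrt m$. Thus $(T_\cP)$ is a Cauchy net. Its limit $T\in qA$ satisfies $\rho(T^*)=S$.

\emph{Step 4: Polar decomposition.} By \eqref{S}, we have $TT^*\geq mq$ and $Tf=\alpha(f)T$ for $f\in C(X)$. So $TT^*$ is invertible in $qAq$ and commutes with $\alpha(C(X))$. Put $v=(TT^*)^{-1/2}T$. Then $vv^*=q$ and $vf=\alpha(f)v$. It follows that $v^*v$ commutes with $C(X)$, and hence lies in $C(X)$. Finally, $vC(X)v^*=\alpha(C(X))=qB$.
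\end{proof}

\section{Equivalent projections and equidecompositions}\label{sec-equi}

Again, let $G\acts X$ be a Stonean system and $A=C(X)\rtimes_rG$. Call $a\in qAp$ \emph{invertible from $p$ to $q$} if there is $b\in pAq$ with $ba=p$ and $ab=q$. This is an open condition on $a$. The following lemma is one step of Gaussian elimination.

\begin{lemma}\label{pivot}
Let $F\subseteq G$ be finite and $a=\sum_{g\in F}u_gf_g$ with $f_g\in C(X)$. Let $P,Q\subseteq X$ be clopen sets such that $qap$ is invertible from $p$ to $q$, and let $x\in P$. Then there are $g\in F$ and a clopen set $R\subseteq P$, with $x\in R$ and $R':=g.R\subseteq Q$, such that $(q-r')a(p-r)$ is invertible from $p-r$ to $q-r'$.

Given $z\in Q$ in place of $x$, the same holds with the condition $x\in R$ replaced by $z\in R'$.
\end{lemma}

\begin{proof}
Let $b$ be the inverse of $qap$. We have $qap=\sum_{g\in F}u_gf'_g$, where $f'_g$ is supported in $P\cap g^{-1}.Q$. Then
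\[
1=E(bqap)(x)=\sum_{g\in F}E(bu_g)(x)f'_g(x).
\]
So for some $g\in F$ we have $g.x\in Q$ and $E(bu_g)(x)\neq0$. By Lemma~\ref{cp}(a), $rbu_gr$ is invertible in $rAr$ for a sufficiently small clopen neighbourhood $R\subseteq P\cap g^{-1}.Q$ of $x$. Hence $rbr'$ is invertible from $r'$ to $r$.

Write $b$ as a $2\times2$ matrix $(b_{ij})$ with respect to $p=r+(p-r)$ and $q=r'+(q-r')$. Both $b$ and $b_{11}=rbr'$ are invertible. So the Schur complement $b_{22}-b_{21}b_{11}^{-1}b_{12}$ is invertible, and its inverse is the lower right corner of the inverse of $b$. That corner is $(q-r')a(p-r)$.

For the last assertion, pass to adjoints.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{equi}]
Approximate a partial isometry from $p$ to $q$ by a finite sum $a=\sum_{g\in F}u_gf_g$, so closely that $qap$ is invertible from $p$ to $q$. Fix an orbit. Its intersections with $P$ and $Q$ are countable and dense in these sets.

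Run through these two countable sets alternately. Whenever the current point has not yet been removed, apply Lemma~\ref{pivot} to what remains of $P$ and $Q$, and remove $R$ and $R'$. The element $a$, and hence the set $F$, stays the same throughout. We obtain elements $g_n\in F$ and pairwise disjoint clopen sets $R_n\subseteq P$ with dense union, such that the sets $g_n.R_n\subseteq Q$ are also pairwise disjoint with dense union.

For $g\in F$, let $P_g$ be the closure of $\bigcup\{R_n:g_n=g\}$. As $X$ is Stonean, these finitely many sets are clopen and pairwise disjoint. By density they cover $P$. For the same reasons, the sets $g.P_g$ partition $Q$.
\end{proof}

\section{Conclusions}\label{sec-concl}

We now combine the three ingredients.

\begin{proof}[Proof of Theorem~\ref{main1}]
Let $A=C(X)\rtimes_rG$, and take $v$ from Theorem~\ref{local}. By Lemma~\ref{simple}(b), there are partial isometries $n_1,\dots,n_k$ normalising $B$ with $\sum_in_in_i^*=1$ and $n_i^*n_i\leq vv^*$. Put $w_i=n_iv$. Then
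\[
p_i:=w_i^*w_i\in C(X),\qquad \sum_iw_iw_i^*=1,\qquad w_iC(X)w_i^*=n_in_i^*B.
\]
The row $(w_1,\dots,w_k)$ shows that $\operatorname{diag}(p_1,\dots,p_k)$ and $\operatorname{diag}(1,0,\dots,0)$ are equivalent in $M_k(A)$. This matrix algebra is the crossed product of the Stonean system $G\times\Z/k\acts X\times\Z/k$. So Theorem~\ref{equi} provides finite clopen partitions $P_i=\bigsqcup_gP_{i,g}$ such that the sets $g.P_{i,g}$ together partition $X$.

Put $v_i=\sum_gu_gp_{i,g}$. These partial isometries normalise $C(X)$, and they satisfy $v_i^*v_i=p_i$ and $\sum_iv_iv_i^*=1$. Hence $U=\sum_iw_iv_i^*$ is a unitary, and
\[
UC(X)U^*=\bigoplus_iw_iC(X)w_i^*=B.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Continuously orbit equivalent free systems have isomorphic transformation groupoids \cite[Theorem~1.2]{Li}, and hence isomorphic reduced crossed products.

Conversely, identify $A=C(X)\rtimes_rG$ with $C_0(Y)\rtimes_rH$. As $A$ is unital, $Y$ is compact. We first show that $H\acts Y$ is topologically free. Fix $y\in Y$, with stabiliser $H_y$. The regular representation $\pi$ of $A$ on $\ell^2(H)$ at $y$ is given by $\pi(f)\delta_h=f(h.y)\delta_h$ for $f\in C(Y)$ and by left translations for $H$. It is sparse.

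By Proposition~\ref{atoms}, there are $x\in X$ and a unit vector $\xi$ with $\pi(f)\xi=f(x)\xi$ for all $f\in C(X)$. By Lemma~\ref{cp}(a), $\xi$ implements the pure state $a\mapsto E(a)(x)$. So $\pi$ has an irreducible subrepresentation, and $\pi(A)'$ has a minimal projection.

An operator commuting with the left translations is a right convolution, and it commutes with $\pi(C(Y))$ exactly when its coefficients are supported in $H_y$. So $\pi(A)'$ is the group von Neumann algebra of $H_y$. For an infinite group this algebra is diffuse. Therefore $H_y$ is finite.

The vectors fixed by the right translations of $H_y$ now form a subrepresentation of $\pi$, namely the orbit representation on $\ell^2(H.y)$. It is faithful because $A$ is simple. If some $h\neq e$ fixed a non-empty open set $V$ pointwise, then for $0\neq f\in C_0(V)$ the non-zero element $u_hf-f$ would act as $0$ on $\ell^2(H.y)$. Hence $H\acts Y$ is topologically free.

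So $C(Y)$ is a Cartan subalgebra of $A$, and by Theorem~\ref{main1} it is unitarily conjugate to $C(X)$. By Theorem~\ref{KR}, the groupoids $G\ltimes X$ and $H\ltimes Y$ are isomorphic. Thus $H\acts Y$ is free and continuously orbit equivalent to $G\acts X$.
\end{proof}

For the two remaining results, recall from \cite{Li} how orbit equivalence controls geometry. Given a continuous orbit equivalence between free systems on compact spaces and a point $x$, the map $\phi(g)=a(g,x)$ is a bijection $G\to H$. For fixed $s\in G$, the element $\phi(sg)\phi(g)^{-1}=a(s,g.x)$ takes only finitely many values, and the same is true for $\phi^{-1}$. So $\phi$ is a bijective coarse equivalence. In particular, if $G$ is finitely generated, then so is $H$, and $\phi$ is bi-Lipschitz.

\begin{proof}[Proof of Theorem~\ref{main3}]
The system $\Z\acts X$ is Stonean. By Theorem~\ref{main2}, we may assume that $Y=X$, that $H$ acts freely, and that every element of $H$ is locally a power of $T$. The group $H$ is bi-Lipschitz equivalent to $\Z$, hence virtually cyclic.

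Suppose that $h\in H$ has finite order $n>1$. The free action of $\langle h\rangle$ has a clopen fundamental domain $P$. Each function $1_{h^j.P}-1_P$ has the form $f\circ T-f$ with $f\in C(X,\Z)$. Summing over $j$, we obtain $1-n1_P=f\circ T-f$ for some $f\in C(X,\Z)$. Then $\{f\equiv0\bmod n\}$ is a proper non-empty clopen $T^n$-invariant set, which is impossible. So $H$ is torsion-free, and therefore $H\cong\Z$.

By \cite[Theorem~3.2]{BT}, two continuously orbit equivalent topologically free $\Z$-actions on compact spaces are conjugate in the above sense, provided that one of them is topologically transitive. This completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{roe}]
We have $C^*_u(G)=C(\beta G)\rtimes_rG$. By Lemma~\ref{cp}(b) and Example~\ref{minsets}, its simple quotients are crossed products of Stonean $G$-systems. So Theorem~\ref{main1} gives the first assertion.

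If a simple quotient of $C^*_u(G)$ is isomorphic to one of $C^*_u(H)$, then the two Stonean systems are continuously orbit equivalent by Theorem~\ref{main2}. This yields a bijective coarse equivalence $G\to H$. Conversely, a bijective coarse equivalence induces an isomorphism $C^*_u(G)\cong C^*_u(H)$, and every unital C*-algebra has a simple quotient.
\end{proof}

\end{document}
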